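\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qand}{\quad\text{and}\quad}
\newcommand{\vnt}{\mathbin{\overline{\otimes}}}
\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bM}{{\mathbb{M}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\B}{{\mathcal{B}}}
\renewcommand{\H}{{\mathcal{H}}}
\renewcommand{\L}{{\mathcal{L}}}
\newcommand{\Y}{{\mathcal{Y}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fB}{{\mathfrak{B}}}
\newcommand{\fD}{{\mathfrak{D}}}
\newcommand{\fF}{{\mathfrak{F}}}
\newcommand{\fM}{{\mathfrak{M}}}
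\newcommand{\fN}{{\mathfrak{N}}}

\begin{document}

\title[Transitive sums of masas]{Transitive Sums of Masas\\ and the Pauli Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sum of two masas can be weak-$*$ dense in $\B(\H)$. Consequently position and one further observable determine every quantum state, pure or mixed. In particular, there is a unitary $U$ on $L^2(\bR)$ such that $|f|$ and $|Uf|$ determine each $f$ up to a constant phase. This proves Wright's conjecture with two observables in place of three. We also show that three orthonormal bases of $\ell^2$ determine every state, and we identify all finite lists of observables which determine states after unitary conjugation. No pair of observables does so with uniform stability.
\end{abstract}

\maketitle

An \emph{observable} on a separable complex Hilbert space $\H$ is a self-adjoint operator $A$, possibly unbounded. A \emph{state} is a positive operator $\rho$ of trace one, and it is \emph{pure} if it has rank one. The \emph{distribution} of $A$ in the state $\rho$ is the probability measure $\Delta \mapsto \Tr(\rho\,\chi_\Delta(A))$. We say that $A_1,\dots,A_m$ \emph{determine states} if no two distinct states give the same $m$ distributions, and that they \emph{determine pure states} if no two distinct pure states do. The subject of this paper is how small $m$ can be when $\H$ is infinite dimensional.

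Pauli \cite{Pauli} asked in 1933 whether position and momentum determine pure states, that is, whether $|f|$ and $|\hat f|$ determine $f \in L^2(\bR)$ up to a constant phase. They do not. A conjecture of Wright, recorded by Vogt \cite{Vogt} in 1978, asserts that three observables are enough. In its usual form, it asks for a unitary $U$ on $L^2(\bR)$ such that $|f|$, $|\hat f|$ and $|Uf|$ determine every $f$ up to a constant phase. See \cite{GKR,Jam,JR} for background.

Three fractional Fourier transforms never suffice \cite{CHST2}. Jaming and Rathmair \cite{JR} found three explicit bounded operators $T_j$ for which the functions $|T_jf|$ determine $f$ up to phase, but these operators are not unitary. Unitarity is a real constraint, since a single positive operator valued measure can determine all states (see \cite{BL}). With observables, the standard method for mixed states is homodyne tomography \cite{VR}, which uses infinitely many. As far as we know, Wright's conjecture has remained open, and no finite family of observables on an infinite dimensional space has been known to determine all states.

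The finite dimensional evidence is against the conjecture. On $\bC^n$, three observables do not determine pure states when $n$ is large \cite{MP}, and the minimal number is four for $n=3$ and for $n \ge 5$ (see \cite{CHST1}). To determine all states, one needs $n+1$.

We prove that in infinite dimensions two observables suffice, even for mixed states, and that one of them may be position (Theorem~\ref{T:two} and Corollary~\ref{C:Wright}). If the observables must be diagonalizable, then the minimal number is three (Corollary~\ref{C:bases}). In general, a finite list of observables can be unitarily conjugated so as to determine states precisely when two of them have no eigenvalues or three of them have infinite spectrum. The answer for pure states is the same (Theorem~\ref{T:lists}). We also find the von Neumann algebras with separable predual whose normal states are determined by two observables. The results on pairs concern uniqueness, and the last section shows that no pair can give uniform stability.

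Our approach is related to the study of transitive spaces by Davidson, Marcoux and Radjavi \cite{DMR}. A subspace $\L \subset \B(\H)$ is \emph{topologically $k$-transitive} if its elements carry any $k$ independent vectors arbitrarily close to any $k$ prescribed vectors. The method of \cite{DMR} is to work in the pre-annihilator
\[
 \L_\perp = \{ T \text{ trace class} : \Tr(LT) = 0 \text{ for all } L \in \L \},
\]
using Azoff's result \cite{Az} that $\L$ is topologically $k$-transitive exactly when $\L_\perp$ has no non-zero element of rank $k$ or less. They deduce that a $k$-transitive subspace of $\bM_n$ has dimension at least $k(2n-k)$ \cite[Theorem~1.2]{DMR}. Two masas (maximal abelian self-adjoint algebras) in $\bM_n$ span at most $2n-1$ dimensions, so their sum is never $2$-transitive for $n \ge 2$. We will see that the sum of two non-atomic masas can be topologically $k$-transitive for every $k$. Our obstructions to uniqueness come from elements of low rank in $\L_\perp$, and the identity behind our three bases resembles a property of the smallest of the Toeplitz spaces of \cite{DMR}.

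Here is the link with observables; for matrices it appears in \cite{HMW}. Write $W^*(A)$ for the von Neumann algebra of bounded Borel functions of $A$, and put $\L = W^*(A_1) + \dots + W^*(A_m)$. Two states have the same distributions if and only if their difference lies in $\L_\perp$. The space $\L_\perp$ is self-adjoint, and its elements have trace zero. Splitting a non-zero self-adjoint element into positive and negative parts shows that it is a multiple of a difference of two states, and these are pure if the element has rank two. This gives two criteria, which we use without further comment.
\begin{itemize}
\item The observables determine states if and only if $\L_\perp = \{0\}$, that is, $\L$ is weak-$*$ dense in $\B(\H)$.
\item They determine pure states if and only if $\L_\perp$ contains no non-zero self-adjoint operator of rank at most two.
\end{itemize}
We write $xy^*$ for the operator $z \mapsto \ip{z,y}x$. A \emph{symmetry} is a self-adjoint unitary.

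\section{Eigenvectors}

We begin with two ways in which an eigenvector produces operators of rank two in a pre-annihilator.

\begin{lem}\label{L:eigen}
Let $\fA$ and $\fB$ be abelian von Neumann algebras on $\H$. Suppose that $a \in \fA$ and $b \in \fB$ are self-adjoint, and that $ax = bx$ for a non-zero vector $x$ which is not an eigenvector of $a$. Then $(\fA+\fB)_\perp$ contains a non-zero self-adjoint operator of rank at most two.
\end{lem}

\begin{proof}
Let
\[
 T = i\big( (ax)x^* - x(ax)^* \big) = i[a,xx^*] = i[b,xx^*] .
\]
This is self-adjoint, and it is non-zero because $x$ is not an eigenvector of $a$. If $c \in \fA$, then $\Tr(cT) = i\Tr([c,a]xx^*) = 0$. The same computation with $b$ applies to $c \in \fB$.
\end{proof}

\begin{eg}
The lemma recovers the known negative answer to Pauli's question. Let $p$ and $q$ be the spectral projections of position and momentum for $[-1,1]$. Then $pqp$ is compact and non-zero, and $p \wedge q = 0$. So $pqp$ has an eigenvector $v = pv$ with eigenvalue $\gamma^2$, where $0 < \gamma < 1$. The non-zero vector $x = v + \gamma^{-1}qv$ satisfies $px = ((1+\gamma)I - q)x$. If it were an eigenvector of $p$, it would also be one of $q$, and $1+\gamma$ would be an integer.
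\end{eg}

\begin{prop}\label{P:atom}
Let $A$ and $B$ be observables on $\H$, where $\dim \H \ge 2$, and suppose that $A$ has an eigenvalue. Then $A$ and $B$ do not determine pure states. If $\H$ is infinite dimensional, this remains true after adjoining finitely many observables with finite spectrum.
\end{prop}

\begin{proof}
Let $e$ be a unit eigenvector of $A$. For $y \perp e$, set $T_y = ye^* + ey^*$. This is self-adjoint, and has rank two when $y \ne 0$. For self-adjoint $c$, we have $\Tr(cT_y) = 2\re\ip{ce,y}$. Hence $T_y$ always annihilates $W^*(A)$. It annihilates $W^*(B)$ when $y$ belongs to the real vector space
\[
 \Y = \{ y \perp e : \re\ip{ce,y} = 0 \text{ for all } c = c^* \in W^*(B) \} .
\]

Evidently $\Y$ contains $(W^*(B)e)^\perp$. It also contains $i(be - \ip{be,e}e)$ for every self-adjoint $b \in W^*(B)$, because a product of commuting self-adjoint operators is self-adjoint. Thus the complex span of $e$ and $\Y$ contains both $W^*(B)e$ and its orthogonal complement, and so it is dense in $\H$. It follows that $\Y \ne \{0\}$, and that $\Y$ is infinite dimensional if $\H$ is.

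An observable with finite spectrum generates a finite dimensional algebra. So finitely many of them impose only finitely many real linear conditions on $y \in \Y$, and in the infinite dimensional case a non-zero solution remains.
\end{proof}

Taking $A = I$ shows that a single observable never determines pure states when $\dim\H \ge 2$.

\section{Two Masas}

In this section, we construct a pair of observables which determine states. The two algebras will nearly share a sequence of symmetries. The small differences between these symmetries, suitably rescaled, will approximate a total set of operators.

Let $\H_0 = L^2[0,1]$, and write $t = \sum_{n\ge1} t_n 2^{-n}$ for the binary expansion of $t$. Let $Z_n$ be multiplication by the Rademacher function $r_n(t) = (-1)^{t_n}$, and let $X_n$ be composition with the map which changes the $n$th digit. These operators are symmetries. Those with different indices commute, and
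\[ X_nZ_n = -Z_nX_n . \]
Let $\fF_n$ be the finite dimensional $*$-algebra generated by $X_j$ and $Z_j$ for $j \le n$, with $\fF_0 = \bC I$. The following facts are standard.

\begin{lem}\label{L:digits}
The sequence $X_n$ converges strongly to $I$, and $\bigcup_n \fF_n$ is weak-$*$ dense in $\B(\H_0)$.
\end{lem}

\begin{proof}
A function which depends on only finitely many digits is fixed by $X_n$ for all large $n$, and such functions are dense. This proves the first claim.

The $Z_n$ generate the masa $L^\infty[0,1]$. So an operator commuting with every $\fF_n$ is multiplication by a function $h$ which is invariant under each change of digit. Then $h$ is orthogonal to every non-empty product of distinct Rademacher functions, and hence is constant. Now apply the double commutant theorem.
\end{proof}

The case $\fM = \bC$ of the next theorem is the statement about two masas. The general case has the same proof, and is needed in Section~\ref{S:lists}.

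\begin{thm}\label{T:two}
Let $\fM$ be a von Neumann algebra on a separable Hilbert space. Put $\fN = \fM \vnt \B(\H_0)$ and $\fD = I \otimes L^\infty[0,1]$. For every $\ep > 0$, there is a unitary $U \in \fN$ with $\|U - I\| < \ep$ such that $\fD + U\fD U^*$ is weak-$*$ dense in $\fN$.
\end{thm}

\begin{proof}
We may assume that $\ep \le 1$. Write $X_n$ and $Z_n$ for $I \otimes X_n$ and $I \otimes Z_n$, and let $\fN_n = \fM \otimes \fF_n$. Then $\fN_{n-1}$ commutes with $X_n$ and $Z_n$. By Lemma~\ref{L:digits}, $X_n \to I$ strongly and $\bigcup_n \fN_n$ is weak-$*$ dense in $\fN$.

Each $\fN_n$ is a von Neumann algebra, so it is the closed span of its symmetries. Its bounded subsets are weak-$*$ separable. Hence there is a countable set $\Sigma$ of symmetries in $\bigcup_n \fN_n$, containing $I$, whose span is weak-$*$ dense in $\fN$. Choose a sequence $S_1,S_2,\dots$ in $\Sigma$ in which every element of $\Sigma$ occurs infinitely often. By inserting copies of $I$, we can arrange that $S_n \in \fN_{n-1}$ for all $n \ge 1$.

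Set $J_n = S_nX_nZ_n \in \fN_n$. Since $S_n$ commutes with $X_n$ and $Z_n$,
\[
 J_n^* = -J_n, \qquad J_n^2 = -I \qand Z_nJ_n = -J_nZ_n .
\]
Let $\theta_n = \ep\, 2^{-n^2}$, and define unitaries in $\fN_n$ by
\[
 V_n = e^{\theta_nJ_n} = (\cos\theta_n) I + (\sin\theta_n) J_n
 \qand U_n = V_n V_{n-1} \cdots V_1 ,
\]
with $U_0 = I$. As $\|U_n - U_{n-1}\| \le \theta_n$, the sequence $U_n$ converges in norm to a unitary $U \in \fN$ with $\|U - I\| \le \sum_{n\ge1} \theta_n < \ep$. Moreover $\theta_{n+j} \le 4^{-n}2^{-j}\theta_n$ for $j \ge 1$, whence
\begin{equation}\label{E:tail}
 \|U - U_n\| \le 4^{-n}\theta_n .
\end{equation}

Now $U_{n-1}$ commutes with $Z_n$, and $Z_nV_n^* = V_nZ_n$. Therefore
\begin{equation}\label{E:rotate}
 U_nZ_nU_n^* = V_n^2Z_n = (\cos 2\theta_n) Z_n + (\sin 2\theta_n) S_nX_n .
\end{equation}
Consider the operators
\[
 C_n = \frac{UZ_nU^* - (\cos 2\theta_n) Z_n}{\sin 2\theta_n} \ \in\ \fD + U\fD U^* .
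\]
Since $\theta_n \le 1/2$, we have $\sin 2\theta_n \ge \theta_n$. So \eqref{E:tail} and \eqref{E:rotate} yield
\begin{equation}\label{E:main}
 \|C_n - S_nX_n\| \le \frac{2\|U - U_n\|}{\sin 2\theta_n} \le 2 \cdot 4^{-n} .
\end{equation}

Fix $S \in \Sigma$, and let $n \to \infty$ through the indices for which $S_n = S$. By \eqref{E:main}, this subsequence of $(C_n)$ is bounded and converges strongly to $S$. Hence it converges to $S$ in the weak-$*$ topology. Thus the weak-$*$ closure of $\fD + U\fD U^*$ contains $\Sigma$, and so it equals $\fN$.
\end{proof}

Wright's conjecture follows, and the momentum distribution is not needed.

\begin{cor}\label{C:Wright}
For every $d \ge 1$ and $\ep > 0$, there is a unitary $W$ on $L^2(\bR^d)$ with $\|W - I\| < \ep$ which has the following property. If $f,g \in L^2(\bR^d)$ satisfy
\[ |f| = |g| \qand |Wf| = |Wg| \quad\text{almost everywhere}, \]
then $g = \lambda f$ for a constant $\lambda$ of modulus one. When $d = 1$ and $Q$ is the position operator, $Q$ and $W^*QW$ determine all states.
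\end{cor}

\begin{proof}
The multiplication algebra $\fD = L^\infty(\bR^d)$ is a non-atomic masa on a separable space, so it is unitarily equivalent to $L^\infty[0,1]$. Theorem~\ref{T:two}, with $\fM = \bC$, provides $W = U^*$ such that $\fD + W^*\fD W$ is weak-$*$ dense. The hypotheses on $f$ and $g$ say that $ff^* - gg^*$ annihilates this space. Hence $ff^* = gg^*$. The last claim holds because $Q$ generates $\fD$ when $d = 1$.
\end{proof}

\begin{eg}
When $\fM = \bC$, the construction is explicit. Take $\Sigma$ to consist of the finite products $\sigma_1\sigma_2\cdots\sigma_k$ with $\sigma_j \in \{I, X_j, Z_j, iX_jZ_j\}$. For a unit vector $f \in L^2[0,1]$, inequality \eqref{E:main} gives
\[
 \Big| \ip{S_nf,f} - \int_0^1 r_n\,
 \frac{|U^*f|^2 - (\cos 2\theta_n)|f|^2}{\sin 2\theta_n} \,dt \Big|
 \le 2 \cdot 4^{-n} + \|X_nf - f\| .
\]
So the state is recovered from the Rademacher coefficients of the two densities alone. The same formula holds for the two densities of a mixed state $\rho$, with $\Tr(S_n\rho)$ on the left and $\|X_n\rho - \rho\|_1$ as the last term.
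\end{eg}

\begin{rem}
In physical terms, $V_n$ couples $S_n$ weakly to a pointer, namely the $n$th digit. Reading an expectation from the small displacement of a pointer is the idea of weak measurement \cite{AAV}, and it has been used for state reconstruction \cite{LB}. There the pointer is an auxiliary system, prepared in a known state. Here all of the pointers are part of the unknown system. The convergence $X_n \to I$ takes the place of preparation: whatever the state may be, its distant digits are nearly in a known state.
\end{rem}

\section{Three Bases}

By Proposition~\ref{P:atom}, two diagonalizable observables are never enough. We now show that three are.

If $k$ and $x$ are orthonormal and $t$ is real, then $(k+tx)(k+tx)^*$ has matrix $\big[ t^{i+j} \big]_{i,j=0}^1$. Up to the order of the columns, these matrices span the $2 \times 2$ Toeplitz matrices. That space is transitive of the minimal dimension three, and three values of the parameter suffice to span it \cite[Examples~1.5 and~3.8]{DMR}. In particular, $xx^*$ is a linear combination of three rank one projections which are as close to $kk^*$ as we wish. We use this in the following form.

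\begin{lem}\label{L:second}
Let $P$ be a projection, and let $k$ and $x$ be unit vectors with $Pk = k$ and $Px = 0$. If $J = xk^* - kx^*$, then
\[
 e^{\theta J}Pe^{-\theta J} + e^{-\theta J}Pe^{\theta J} - 2P
 = 2\sin^2\theta\, (xx^* - kk^*) .
\]
\end{lem}

\begin{proof}
The unitaries $e^{\pm\theta J}$ fix the range of $P - kk^*$ pointwise, and send $k$ to $(\cos\theta)k \pm (\sin\theta)x$. When the projections onto these two vectors are added, the cross terms cancel, leaving $2\cos^2\theta\, kk^* + 2\sin^2\theta\, xx^*$.
\end{proof}

\begin{thm}\label{T:three}
Let $P_1,P_2,\dots$ be an infinite sequence of non-zero, mutually orthogonal projections on $\H$ with sum $I$, and let $\ep > 0$. There are unitaries $U_+$ and $U_-$ with $\|U_\pm - I\| < \ep$ such that the linear span $\L$ of
\[ \{ P_n,\ U_+P_nU_+^*,\ U_-P_nU_-^* : n \ge 1 \} \]
is weak-$*$ dense in $\B(\H)$. If every $P_n$ has rank one, then $\L$ is dense in the trace class for the trace norm.
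\end{thm}

\begin{proof}
Pick unit vectors $k_n \in P_n\H$. The subspaces $(P_1 + \dots + P_{n-1})\H$ increase and have dense union. So we can pick unit vectors $x_n$ in $(P_1 + \dots + P_{n-1})\H$, for $n \ge 2$, such that every unit vector of $\H$ is the limit of a subsequence of $(x_n)$.

Let $J_n = x_nk_n^* - k_nx_n^*$ and $\theta_n = \delta^{3^n}$, where $\delta = \min\{\ep,1\}/2$. Define
\[ U_{\pm,n} = e^{\pm\theta_nJ_n} \cdots e^{\pm\theta_2J_2} . \]
Since $\theta_{n+1} = \theta_n^3$, these converge in norm to unitaries $U_\pm$ with $\|U_\pm - I\| < \ep$ and $\|U_\pm - U_{\pm,n}\| \le 2\theta_n^3$. For $j < n$, we have $J_jP_n = P_nJ_j = 0$. Thus $U_{\pm,n}P_nU_{\pm,n}^* = e^{\pm\theta_nJ_n}P_ne^{\mp\theta_nJ_n}$, and so
\begin{equation}\label{E:three}
 \big\| U_\pm P_nU_\pm^* - e^{\pm\theta_nJ_n}P_ne^{\mp\theta_nJ_n} \big\| \le 4\theta_n^3 .
\end{equation}
Put
\[
 C_n = \frac{U_+P_nU_+^* + U_-P_nU_-^* - 2P_n}{2\sin^2\theta_n} \in \L .
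\]
By Lemma~\ref{L:second}, \eqref{E:three} and the inequality $\sin\theta_n \ge \theta_n/2$,
\[ \| C_n - (x_nx_n^* - k_nk_n^*) \| \le 16\,\theta_n . \]
The $k_n$ are orthonormal, so $k_nk_n^* \to 0$ in the weak-$*$ topology. Hence for each unit vector $x$, a subsequence of $(C_n)$ converges weak-$*$ to $xx^*$. Therefore $\L$ is weak-$*$ dense.

If $P_n$ has rank one, then \eqref{E:three} also holds in the trace norm, and $k_nk_n^* = P_n$. Thus $\|C_n + P_n - x_nx_n^*\|_1 \le 16\,\theta_n$. So the trace norm closure of $\L$ contains every $xx^*$.
\end{proof}

\begin{cor}\label{C:bases}
There are three orthonormal bases of $\ell^2$ with the following properties.
\begin{enumerate}
\item[(a)] A bounded operator is determined by its three diagonals. In particular, the bases determine all states.
\item[(b)] If $\rho_j$ and $\rho$ are states and $\ip{\rho_je,e} \to \ip{\rho e,e}$ for each vector $e$ of the three bases, then $\|\rho_j - \rho\|_1 \to 0$.
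\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{T:three} to projections of rank one. Part (a) is immediate. In (b), we obtain $\Tr(\rho_jF) \to \Tr(\rho F)$ for all $F$ of finite rank. Thus $P\rho_jP \to P\rho P$ for each finite rank projection $P$. By the Cauchy--Schwarz inequality, every state $\sigma$ satisfies
\[ \|\sigma - P\sigma P\|_1 \le 2\big(1 - \Tr(\sigma P)\big)^{1/2} . \]
Hence $\limsup_j \|\rho_j - \rho\|_1 \le 4(1 - \Tr(\rho P))^{1/2}$, and this can be made arbitrarily small.
\end{proof}

\section{Prescribed Observables}\label{S:lists}

The two constructions, together with Proposition~\ref{P:atom}, account for every finite list of observables. To apply them, we pass to suitable subalgebras.

\begin{lem}\label{L:sub}
Let $A$ be an observable on a separable infinite dimensional Hilbert space $\H$.
\begin{enumerate}
\item[(a)] If $A$ has no eigenvalues, then $W^*(A)$ has a unital subalgebra which is unitarily equivalent to $I \otimes L^\infty[0,1]$ on $\ell^2 \otimes \H_0$.
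\item[(b)] If $A$ has infinite spectrum, then $W^*(A)$ contains an infinite sequence of mutually orthogonal projections of infinite rank with sum $I$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The algebra $W^*(A)$ is non-atomic with separable predual, so it is isomorphic to $L^\infty([0,1]^2)$. Let $\fD \cong L^\infty[0,1]$ consist of the functions of the second variable. Partition the range of the first variable into infinitely many intervals of positive length, and let $p_j$ be the corresponding projections. Each $p_j\H$ reduces $\fD$, and $\fD$ acts faithfully and normally on it. So each of these summands has multiplicity at least one almost everywhere, and $\fD$ has uniform infinite multiplicity on $\H$. The claim now follows from multiplicity theory.

(b) There are infinitely many disjoint open intervals which meet the spectrum. Their spectral projections are non-zero and mutually orthogonal. Divide them into infinitely many infinite families, and take the sum of each family. Finally, add the complement of the total to the first of these sums.
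\end{proof}

\begin{thm}\label{T:lists}
Let $A_1,\dots,A_m$ be observables on a separable infinite dimensional Hilbert space. The following are equivalent.
\begin{enumerate}
\item There are unitaries $U_i$ such that $U_1A_1U_1^*,\dots,U_mA_mU_m^*$ determine states.
\item There are unitaries $U_i$ such that $U_1A_1U_1^*,\dots,U_mA_mU_m^*$ determine pure states.
\item At least two of the $A_i$ have no eigenvalues, or at least three of the $A_i$ have infinite spectrum.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2).

Suppose that (3) fails. Adjoining $I$ if necessary, we may assume that $m \ge 2$. Order the list so that $A_i$ has finite spectrum for $i \ge 3$. One of $A_1$ and $A_2$ has an eigenvalue. These properties survive unitary conjugation, so (2) fails by Proposition~\ref{P:atom}.

Now assume (3). Suppose first that $A_1$ and $A_2$ have no eigenvalues. Identify $\H$ with $\ell^2 \otimes \H_0$, and take $\fD$ and $U$ from Theorem~\ref{T:two} with $\fM = \B(\ell^2)$. By Lemma~\ref{L:sub}(a), we can conjugate $A_1$ and $A_2$ so that their algebras contain $\fD$ and $U\fD U^*$ respectively. This gives (1).

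Suppose instead that $A_1$, $A_2$ and $A_3$ have infinite spectrum. Any two sequences of projections as in Lemma~\ref{L:sub}(b) are unitarily equivalent. Fix one such sequence $(P_n)$, and apply Theorem~\ref{T:three}. We can conjugate the three observables so that their algebras contain $(P_n)$, $(U_+P_nU_+^*)$ and $(U_-P_nU_-^*)$ respectively. Again (1) follows.
\end{proof}

\begin{cor}
An observable $A$ on a separable infinite dimensional space belongs to a pair which determines states if and only if it has no eigenvalues. In that case, the other member may be taken to be $UAU^*$, where $U$ is a unitary arbitrarily close to $I$ in norm.
\end{cor}

\begin{proof}
Combine Proposition~\ref{P:atom}, Lemma~\ref{L:sub}(a) and Theorem~\ref{T:two}.
\end{proof}

\begin{eg}
There is no restriction on multiplicity. For a system of $N$ particles, with state space $L^2(\bR^{3N})$, one coordinate of one particle and a single further observable determine the state of the whole system.
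\end{eg}

One may also prescribe an algebra in which the observables must lie. Wogen \cite{Wog} proved that a properly infinite von Neumann algebra on a separable space is singly generated, so that it is generated by two abelian self-adjoint subalgebras. The next result shows that sums suffice, with no products taken.

\begin{thm}
A von Neumann algebra $\fM$ on a separable Hilbert space is the weak-$*$ closure of a sum of two abelian self-adjoint subalgebras if and only if its finite central summand is abelian.
\end{thm}

\begin{proof}
Write $\fM = \fM_f \oplus \fM_\infty$, where $\fM_f$ is finite and $\fM_\infty$ is properly infinite, and either may be absent. Since $\fM_\infty \cong \fM_\infty \vnt \B(\H_0)$, Theorem~\ref{T:two} provides two abelian self-adjoint subalgebras with dense sum in $\fM_\infty$. If $\fM_f$ is abelian, adjoin it to each of them as a direct summand.

Conversely, suppose that $\fM$ has two such subalgebras and that $\fM_f \ne \{0\}$. Their images $\fA$ and $\fB$ in $\fM_f$ have dense sum. Let $\tau$ be a faithful normal tracial state on $\fM_f$. For $a \in \fA$ and $b \in \fB$, the normal functional
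\[ c \mapsto \tau([a,b]c) = \tau(b[c,a]) = \tau(a[b,c]) \]
vanishes on $\fA + \fB$, and hence on $\fM_f$. Taking $c = [a,b]^*$ gives $[a,b] = 0$. So $\fA + \fB$ is a commuting set, and its closure $\fM_f$ is abelian.
\end{proof}

In particular, two observables determine all normal states of any infinite factor with separable predual.

\section{Stability}

Our reconstruction from two observables divides by the very small numbers $\sin 2\theta_n$. Some instability is unavoidable.

\begin{prop}\label{P:unstable}
Let $A$ and $B$ be any observables on $\H$, where $\dim \H \ge 2$. There are unit vectors $f_n$ and $g_n$ with $\ip{g_n,f_n} \to 0$ such that the distributions of $A$ in these two states coincide, while the total variation distance between the distributions of $B$ tends to $0$.
\end{prop}

\begin{proof}
Choose masas $\fA \supset W^*(A)$ and $\fB \supset W^*(B)$. Applying a unitary in $\fA$ to a vector does not change the distribution of $A$, and similarly for $\fB$ and $B$. If $\fA = \fB$, take a non-trivial projection $p \in \fA$ and a unit vector $f$ with $\|pf\|^2 = 1/2$. Then $f_n = f$ and $g_n = (2p - I)f$ will do.

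Otherwise the two masas do not commute, so there are symmetries $u \in \fA$ and $v \in \fB$ for which the unitary $w = vu$ is not self-adjoint. Choose a non-real $\lambda$ in the spectrum of $w$, and unit vectors $f_n$ with $\|wf_n - \lambda f_n\| \to 0$. Let $g_n = uf_n$. Since $wu = uw^*$, we have $\|wg_n - \bar\lambda g_n\| \to 0$. As $w$ is normal and $\lambda \ne \bar\lambda$, it follows that $\ip{g_n,f_n} \to 0$. Finally,
\[ \|g_n - \lambda vf_n\| = \|wf_n - \lambda f_n\| \to 0 , \]
and $\lambda vf_n$ gives the same distribution of $B$ as $f_n$ does.
\end{proof}

The continuity in Corollary~\ref{C:bases}(b) was obtained from finite rank operators in the span. For two observables there are none.

\begin{prop}
If $A$ and $B$ determine pure states and $\dim\H \ge 2$, then $W^*(A) + W^*(B)$ contains no non-zero compact operator.
\end{prop}

\begin{proof}
We first claim that non-trivial projections $p \in W^*(A)$ and $q \in W^*(B)$ cannot commute. If they did, then after replacing $q$ by $I - q$ if necessary, both $pq$ and $(I-p)(I-q)$ would be non-zero. For non-zero vectors $x$ and $y$ in their respective ranges, $xy^* + yx^*$ would annihilate both algebras.

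It suffices to consider a compact operator $K = a - b$, where $a \in W^*(A)$ and $b \in W^*(B)$ are self-adjoint. If $x \ne 0$ and $Kx = \lambda x$, then $(a - \lambda I)x = bx$. By Lemma~\ref{L:eigen}, $x$ is an eigenvector of $a$, and hence also of $b$. The eigenvectors of $K$ span $\H$, so $a$ and $b$ commute. By the claim, one of them is scalar, and thus $K$ belongs to $W^*(A)$ or to $W^*(B)$. If $K \ne 0$, that algebra contains a non-zero projection of finite rank. The corresponding observable then has an eigenvalue, contrary to Proposition~\ref{P:atom}.
\end{proof}

So although $W - I$ in Corollary~\ref{C:Wright} may have arbitrarily small norm, it cannot be compact. We have not determined the least number of observables which recover pure states with uniform stability; by Proposition~\ref{P:unstable}, it is at least three. Nor do we know whether position and momentum can be completed by a third observable with pure point spectrum.

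\end{document}
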